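\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\HH}{\mathrm{HH}}

\title[A Cartan calculus for HOMFLY-PT homology]{A Cartan calculus for HOMFLY-PT homology and Bennequin-type inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a de Rham differential on HOMFLY-PT homology, and deduce that the Lie superalgebra $\mathfrak{sl}(2|1)$ acts on the reduced homology of every knot. It follows that Rasmussen's $\mathfrak{sl}_1$ spectral sequence degenerates after its first differential away from a single line of gradings, and everywhere for positive braid knots. The same calculus gives a new Bennequin-type inequality. It also shows that the leading part of the Plamenevskaya invariant is determined by the classical invariants, and that on each knot type all but finitely many of Wu's $\mathfrak{sl}_N$ transverse invariants are non-effective.
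\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Motivations and statement of results}

A knot in the standard contact $\mathbb{R}^3$ is \emph{transverse} if it meets all the contact planes transversely. Any such knot is the closure of a braid \cite{Bennequin}. Its \emph{self-linking number} $sl$ is the writhe of the braid minus the number of strands. An invariant is called \emph{effective} if it separates two transverse knots having the same smooth type and the same self-linking number.

Plamenevskaya \cite{Plamenevskaya} attached to a transverse knot a class $\psi$ in Khovanov homology. Wu \cite{Wu} defined analogues $\psi_N$ in $\mathfrak{sl}_N$ homology, with $\psi_2=\psi$. Whether these classes are effective is a long-standing problem \cite{LNS,KL}. Collari \cite{Collari1,Collari2} measured the order of vanishing of $\psi$ by his $c$-invariants, and compared them with the Rasmussen invariant through a Bennequin-type inequality.

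The class $\psi_N$ can be viewed as a map from $\mathfrak{sl}_N$ homology to the one-dimensional $\mathfrak{sl}_1$ homology. Both are limits of Rasmussen's spectral sequences, which start at HOMFLY-PT homology. In this paper we study the situation there. We realise the HOMFLY-PT complex of a braid as a complex of rational differential forms, and show that it is closed under the operations of Cartan calculus.

All coefficients are rational. Denote by $\Hb(K)$ the reduced HOMFLY-PT homology of a knot $K$. Its gradings $a$, $q$ and $\tau$ are normalised as in \cite{DGR}, so that the positive trefoil has Poincar\'e polynomial $a^2q^{-2}+a^2q^2\tau^2+a^4\tau^3$. Let $d_1$ be the first differential in Rasmussen's $\mathfrak{sl}_1$ spectral sequence \cite{Rasmussen}, scaled as in Section \ref{sec:background}. It has degree $a^{-2}q^2\tau^{-1}$. Our main result is proved in Section \ref{sec:action}.

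\begin{theorem}\label{thm:main}
For every knot $K$ there is an operator $\delta$ on $\Hb(K)$, of degree $a^2q^{-2}\tau$, such that
\[ \delta^2=0\qquad\text{and}\qquad d_1\delta+\delta d_1=\frac{q+a}{2}.\]
The triple $(\Hb(K),d_1,\delta)$ is a knot invariant. The operators $d_1$ and $\delta$ extend the $\mathfrak{sl}_2$-action of Gorsky, Hogancamp and Mellit \cite{GHM} to an action of $\mathfrak{sl}(2|1)$.
\end{theorem}

Dunfield, Gukov and Rasmussen \cite{DGR} predicted that the homology of $d_1$ is one-dimensional. Rasmussen obtained this only in the limit of a spectral sequence, which may have higher differentials. Theorem \ref{thm:main} confines these to one line, and it also constrains the Poincar\'e polynomial. For $m\geq 0$ let
\[ Z_m=a^{2m}\sum_{i=0}^{m}q^{4i-2m}\tau^{2i}+a^{2m+2}\sum_{i=1}^{m}q^{4i-2m-2}\tau^{2i+1}\]
be the Poincar\'e polynomial of the torus knot $T(2,2m+1)$, and set $Z_{-m}=Z_m(a^{-1},q^{-1},\tau^{-1})$.

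\begin{corollary}\label{cor:structure}
Let $K$ be a knot.
\begin{enumerate}
\item The homology of $(\Hb(K),d_1)$ is supported on the line $q+a=0$. It is one-dimensional if $K$ is the closure of a braid word with at most one negative letter.
\item The Poincar\'e polynomial of $\Hb(K)$ has the form
\[ \sum_{i=1}^{r}\tau^{b_i}Z_{m_i}+(1+a^2q^{-2}\tau)(1+a^2q^2\tau^3)\,Q,\]
where $Q$ has non-negative coefficients, and $r$ is at most the dimension of the part of $\Hb(K)$ with $q+a=0$. For a positive braid knot of genus $g$ the first sum is $Z_g$.
\end{enumerate}
\end{corollary}

In particular, the prediction holds for all positive torus knots and all algebraic knots.

We return to transverse knots. Let $S(K)$ be the $a$-grading of the class which survives the $\mathfrak{sl}_1$ spectral sequence. The next three results are proved in Section \ref{sec:transverse}.

\begin{theorem}[Bennequin-type inequalities]\label{thm:bennequin}
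There are commuting operators $e_0=1,e_1,e_2,\dots$ on $\Hb(K)$, with $e_j$ of degree $q^{2j}$, which are knot invariants and have the following property. If $e_j$ is non-zero in $a$-grading $a_0$, then every transverse representative $T$ of $K$ satisfies
\[ sl(T)+2j+1\leq a_0.\]
Moreover, $sl(T)+1\leq S(K)$, and $sl(T)+3\leq S(K)$ whenever $S(K)<0$.
\end{theorem}

The case $j=0$, and with it the bound $sl+1\leq S$, is the known homological Morton-Franks-Williams inequality \cite{DGR,Wu}.

The $\mathfrak{sl}_N$ spectral sequence gives unreduced $\mathfrak{sl}_N$ homology $H_N$ an increasing filtration $\mathscr{F}_a$. We regard $\psi_N$ as a linear form on $H_N$.

\begin{theorem}\label{thm:psi}
Let $T$ and $T'$ be transverse representatives of $K$ with the same self-linking number, and let $N\geq 2$. There is a filtered isomorphism $\Phi:H_N(T)\to H_N(T')$, preserving the gradings, such that
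\[ \psi_N(T')\circ\Phi=\psi_N(T)\quad\text{on}\quad \mathscr{F}_{S(K)}H_N(T).\]
If $\psi_N(T)$ is non-zero on this subspace, then $T$ has maximal self-linking number.
\end{theorem}

\begin{corollary}\label{cor:largeN}
Suppose that the maximal self-linking number of $K$ is attained by a braid word with $\nu$ negative letters, and let $N\geq\nu+2$. Then the equality in Theorem \ref{thm:psi} holds on the whole of $H_N(T)$, so $\psi_N$ is not effective on $K$. Furthermore, $\psi_N(T)\neq 0$ if and only if $sl(T)=S(K)-1$, and this forces $sl(T)\geq -1$.
\end{corollary}

We do not settle the effectiveness of $\psi$ itself. Theorem \ref{thm:psi} applies to $N=2$, but it says nothing above filtration level $S(K)$.

\begin{remark}
The closest earlier results are the following. Khovanov and Rozansky \cite{Witt} made the positive half of the Witt algebra act on HOMFLY-PT homology. Their operators play the role of Lie derivatives, and our twisting of the bimodules is modelled on theirs. Chandler and Gorsky \cite{CG} studied the invariant $S$ and the interaction of the $\mathfrak{sl}_2$-action with Rasmussen's differentials. All these operators preserve or lower the $a$-grading, whereas $\delta$ raises it. For torus knots, cancelling differentials appear in the conjectural Cherednik algebra model of \cite{GORS}.
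\end{remark}

\section{HOMFLY-PT homology and its differentials}\label{sec:background}

This section recalls known material, in a form adapted to our purposes.

\subsection{Rouquier complexes and states}

Let $R=\Q[x_1,\dots,x_n]$, with field of fractions $\K$, and let $B_i=R\otimes_{R^{s_i}}R$. Fix a braid word $\beta=\sigma_{i_1}^{\pm1}\cdots\sigma_{i_c}^{\pm1}$ on $n$ strands whose closure is a knot. For $J\subseteq\{1,\dots,c\}$, let $\mathcal{O}_J$ be the tensor product over $R$ whose $j$-th factor is $B_{i_j}$ if $j\in J$, and $R$ otherwise.

The bimodule $\mathcal{O}_J$ is a commutative algebra. It is generated by variables $x^{(j)}_l$, attached to the $l$-th position after the $j$-th letter. The left and right actions of $R$ are through $x_l=x_l^{(0)}$ and $x_l'=x_l^{(c)}$. Put
\[\alpha_j=x^{(j-1)}_{i_j}-x^{(j-1)}_{i_j+1}.\]

A \emph{state} of $J$ is a subset $I\subseteq J$. Let the strands cross exactly at the letters in $I$, and label them $x_1,\dots,x_n$ at the beginning of the word. Sending each variable to the label of its strand defines a homomorphism $\mathcal{O}_J\to R$. Together, these homomorphisms identify $\K\otimes_R\mathcal{O}_J$ with the algebra of $\K$-valued functions on the states. Notice that the value of $\alpha_j$ at $I$ is non-zero, and does not depend on $J$. A state is \emph{closed} if its permutation is trivial. Define
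\[ L_J=\mathcal{O}_J\cdot\prod_{j\in J\text{ negative}}\alpha_j^{-1}\ \subset\ \K\otimes_R\mathcal{O}_J .\]

For $j\notin J$, functions can be restricted from the states of $J\cup\{j\}$ to those of $J$, or extended by zero in the opposite direction. Let $\partial_j$ be the restriction if the $j$-th letter is positive, and the extension if it is negative. Let $b_j$ be the other map. Both are given the usual signs of a cube, so that the $b_j$ anticommute and square to zero. Set
\[\partial=\sum_j\partial_j\qquad\text{and}\qquad \chi_j=\alpha_jb_j.\]

Restriction is the multiplication $B_i\to R$. Extension by zero followed by $\alpha_j$ is the map $R\to B_i$ sending $1$ to $x_i\otimes 1-1\otimes x_{i+1}$. Hence $(\bigoplus_J L_J,\partial)$ is the Rouquier complex of $\beta$ \cite{Rouquier}, and the $\chi_j$ are its standard dot-sliding homotopies.

\subsection{Gradings}

The Hochschild cohomology $\HH(L_J)$ is the cohomology of $L_J\otimes\Lambda(\theta_1,\dots,\theta_n)$ with respect to multiplication by $\sum_l(x_l-x_l')\theta_l$. Set
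\[C(\beta)=\bigoplus_J\HH(L_J)\qquad\text{and}\qquad H(\beta)=H(C(\beta),\partial).\]
We use three gradings:
\begin{enumerate}
\item the \emph{level} $k$, which is the degree in the $\theta_l$;
\item the \emph{weight} $\wt$, for which all the $x^{(j)}_l$ and $\theta_l$ have degree one;
\item the degree $t$, which is the number of negative letters in $J$ minus the number of positive ones.
\end{enumerate}
If $\beta$ has $\nu$ negative letters, then $C(\beta)$ is supported in the range
\begin{equation}\label{eq:range}
k\geq 0,\qquad \wt\geq k-\nu.
\end{equation}

Put $x=\frac1n\sum x_l$ and $\theta=\frac1n\sum\theta_l$. Then $C(\beta)=\Cb(\beta)\otimes\Q[x]\otimes\Lambda(\theta)$, where $\Cb(\beta)$ is built from the differences of the variables. The homology $\Hb(\beta)$ of $\Cb(\beta)$ can also be identified with $H(\beta)/(x,\theta)H(\beta)$. With the gradings
\[ a=sl(\beta)+1+2k,\qquad q=2\wt-a,\qquad \tau=k-t,\]
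it is the reduced HOMFLY-PT homology of the closure \cite{KR2,Khovanov}.

We need the following known facts. The space $\Hb(\beta)$ is finite-dimensional, and every $x_l$ acts on $H(\beta)$ as $x$ \cite{Rasmussen}. Each $\HH(L_J)$ is a finitely generated \emph{free} $R$-module \cite{Rasmussen,WW}.

\subsection{Spectral sequences and transverse invariants}\label{sec:ss}

Let $W(X)=X^{N+1}/(N+1)$. The operator
\[\sum_l\frac{W(x_l)-W(x_l')}{x_l-x_l'}\,\frac{\partial}{\partial\theta_l}\]
induces a differential $d_N$ on $C(\beta)$ which commutes with $\partial$. Let $C_N(\beta)$ be the total complex of $\partial$ and $d_N$, and let $H_N(\beta)$ be its homology.

\begin{theorem}[Rasmussen \cite{Rasmussen}; see also \cite{Becker,CG}]
The homology of $(C(\beta),d_N)$ is concentrated in level zero. With the differential $\partial$, it is the Khovanov-Rozansky $\mathfrak{sl}_N$ complex \cite{KR1}. Hence the filtration of $C_N(\beta)$ by level gives a spectral sequence from $H(\beta)$ to $\mathfrak{sl}_N$ homology, whose $r$-th differential lowers the level by $r$.\qed
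\end{theorem}

We write $\mathscr{F}_{a_0}H_N$ for the image of the homology of the subcomplex where $a\leq a_0$. In our conventions $H_2$ is the dual of Khovanov homology (cf.\ \cite{Hughes}).

The level zero part of $\HH(L_\emptyset)$ is $R$. Let $\lambda:C(\beta)\to\Q$ be the constant term of this component. It vanishes on the image of $d_N$. It also vanishes on the image of $\partial$, because $\HH^0(B_i)\to R$ has image $(x_i-x_{i+1})$. So it induces a linear form $\psi_N(\beta)$ on $H_N(\beta)$.

This form is dual to the element $\prod x_l^{N-1}$ of the oriented resolution. That is, it is Wu's invariant, and Plamenevskaya's for $N=2$. For $N\geq2$ it vanishes on negative stabilisations \cite{Plamenevskaya,Wu}. The $\mathfrak{sl}_1$ complex is a single copy of $\Q$, located at $J=\emptyset$. Thus $\psi_1:H_1(\beta)\to\Q$ is an isomorphism, and $S(K)$ is the least $a_0$ such that $\mathscr{F}_{a_0}H_1\neq0$.

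\subsection{The $\mathfrak{sl}_2$-action}

\begin{theorem}[Gorsky-Hogancamp-Mellit \cite{GHM}]\label{thm:GHM}
There is a chain map on $\Cb(\beta)$ of the form
\[E=\sum_{j,l}c_{jl}\,\chi_j\chi_l,\qquad c_{jl}\in\Q,\]
such that, for all $m\geq0$, the operator $E^m$ is an isomorphism from the part of $\Hb(\beta)$ with $q=-2m$ to the part with $q=2m$.\qed
\end{theorem}

This is the operator $F_2$ of \cite{GHM}, in the case of the reduced homology of a knot. Up to normalisation, it is the sum of the products of two dot-sliding homotopies, taken in the order in which they are met along the knot. We will not need the values of the coefficients.

\section{A Cartan calculus}

\subsection{Differential forms}

After tensoring with $\K$, a state which is not closed contributes an acyclic Koszul complex. A closed state contributes $\K\otimes\Lambda(\theta_1,\dots,\theta_n)$ with zero differential. We identify this algebra with the algebra $\Omega_\K$ of rational differential forms by setting $\theta_l=dx_l$. By freeness, we obtain an inclusion
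\[\HH(L_J)\ \subset\ \bigoplus_{I\subseteq J\text{ closed}}\Omega_\K .\]

For $f\in\Q[X]$, consider the following operators on $\Omega_\K$:
\[\delta=\sum_l\theta_l\frac{\partial}{\partial x_l},\qquad \iota_f=\sum_lf(x_l)\frac{\partial}{\partial\theta_l},\qquad p_f=\sum_lf(x_l)\,\theta_l\frac{\partial}{\partial\theta_l}.\]
Let $D_f$ be the $\K$-algebra endomorphism sending $\theta_l$ to $f(x_l)\theta_l$. We let these operators act on each closed state separately. Notice that $d_N=\iota_{X^N}$.

To show that they preserve $\HH(L_J)$, we describe this module near a diagonal. Fix $u\neq v$, put $\alpha=x_u-x_v$, and let $A$ be the localisation of $R$ at the prime $(\alpha)$. Let $\Omega_A=A\otimes\Lambda(\theta_1,\dots,\theta_n)$, and let $\Omega_A(\log)$ be the algebra generated by $\Omega_A$ and $d\alpha/\alpha$.

\begin{lemma}\label{lem:local}
The module $A\otimes_R\HH(L_J)$ is a direct sum of submodules of the form $\xi\cdot\Omega_A$ or $\xi\cdot\alpha^m\,\Omega_A(\log)$, where $m\in\mathbb{Z}$ and $\xi$ is a $\Q$-valued function on the closed states.
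\end{lemma}

\begin{proof}
We first show, by induction on the length of the word, that $A\otimes\mathcal{O}_J$ is a product of algebras of the following kind. The states of a factor are parametrised by signs $\eta_1,\dots,\eta_r$, for some $r\geq0$, and the factor is
\[\bigoplus_{G\subseteq\{1,\dots,r\}}A\cdot\prod_{i\in G}(\eta_i\alpha).\]
Two of the variables $x_l'$, which we call \emph{special}, equal $\frac12(x_u+x_v\pm\eta_r\alpha)$, where $\eta_0=1$. The other ones are the $x_l$ with $l\neq u,v$, in some order.

A further letter in $J$ adjoins a root of $(Y-y_1)(Y-y_2)$, where $y_1$ and $y_2$ are the two variables entering that letter. If they are not both special, then $y_1-y_2$ is a unit, and the factor is replaced by two copies of itself. If both are special, the polynomial is $(Y-x_u)(Y-x_v)$, and we are adjoining $\eta_{r+1}\alpha$ for a new sign $\eta_{r+1}$. This completes the induction.

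In such a factor each $\alpha_j$ with $j\in J$ is either a unit or of the form $\pm\eta_i\alpha$ with $i<r$. If $x_l'\neq x_l$ for some $l\neq u,v$, then $x_l-x_l'$ is a unit and the factor has no Hochschild cohomology. So assume that $x_l'=x_l$ for all $l\neq u,v$.

If $r=0$, then the strands labelled $x_u$ and $x_v$ never meet. They keep their order, so the unique state is closed, and it contributes $\Omega_A$.

Suppose that $r\geq1$. Choose the sign $\eta_r$ so that $x_u'-x_v'=\eta_r\alpha$. The closed states are those with $\eta_r=1$. Our factor of $A\otimes L_J$ is a direct sum of bimodules $\xi\alpha^mB$, where $B=A\oplus A\eta_r\alpha$ and $\xi$ is a monomial in $\eta_1,\dots,\eta_{r-1}$. The Koszul differential is multiplication by $\frac12(1-\eta_r)\alpha\,d\alpha$.

Multiplication by $(1-\eta_r)\alpha$ on $B$ has kernel $A(1+\eta_r)\alpha$, and evaluation at $\eta_r=1$ identifies its cokernel with $A$. On the closed states, the cohomology of $B$ is therefore $\alpha\,\Omega_A+d\alpha\wedge\Omega_A=\alpha\,\Omega_A(\log)$.
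\end{proof}

\begin{proposition}\label{prop:cartan}
The operators $\delta$, $\iota_f$, $p_f$ and $D_f$ preserve $C(\beta)$ and commute with $\partial$. They satisfy
\[\delta^2=0,\qquad \delta\iota_X+\iota_X\delta=\wt,\qquad \iota_gp_f-p_f\iota_g=\iota_{fg},\qquad \iota_gD_f=D_f\iota_{fg}.\]
The operators $\delta$ and $\iota_X$ also preserve $\Cb(\beta)$.
\end{proposition}

\begin{proof}
A finitely generated free $R$-module is the intersection of its localisations at the primes of height one. So it suffices to show that each of these localisations is preserved. At a prime containing no $x_u-x_v$, the algebra $\mathcal{O}_J$ splits completely, and we get the regular forms on each closed state. These are preserved.

At the other primes we use Lemma \ref{lem:local}. The exterior derivative $\delta$ preserves $\Omega_A$ and $\alpha^m\Omega_A(\log)$. The remaining operators are $\K$-linear derivations or algebra maps which preserve $\Omega_A$. Put $f^{[1]}=(f(x_u)-f(x_v))/\alpha$, which is a polynomial. Then
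\begin{equation}\label{eq:dlog}
\iota_f\Big(\frac{d\alpha}{\alpha}\Big)=f^{[1]},\qquad p_f\Big(\frac{d\alpha}{\alpha}\Big)=D_f\Big(\frac{d\alpha}{\alpha}\Big)=f(x_u)\frac{d\alpha}{\alpha}+f^{[1]}\theta_v,
\end{equation}
so they preserve $\Omega_A(\log)$ as well.

The matrix of $\partial$ with respect to the states has entries $0$ and $\pm1$. Hence $\partial$ commutes with all four operators. The relations hold in $\Omega_\K$; the second one is Cartan's formula for the Euler vector field. Finally, $\Cb(\beta)$ consists of the forms in $C(\beta)$ which involve only the differences $x_u-x_v$ and their differentials. This condition is preserved by $\delta$ and $\iota_X$.
\end{proof}

Since $\theta_l=\delta x_l-x_l\delta$, every $\theta_l$ acts on $H(\beta)$ as $\theta$. It follows that $p_f\theta-\theta p_f=f(x)\theta$ on $H(\beta)$. Thus $p_f$ descends to the quotient $\Hb(\beta)$.

\subsection{Markov moves}

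\begin{proposition}\label{prop:markov}
Let $\beta$ and $\beta'$ have smoothly isotopic closures, and let $r=(sl(\beta)-sl(\beta'))/2$. Then $C(\beta)$ and $C(\beta')$ are related by a zigzag of quasi-isomorphisms for $\partial$, all commuting with $\delta$ and with every $\iota_f$. The induced isomorphism $\Phi:H(\beta)\to H(\beta')$ preserves the weight, raises $k$ and $t$ by $r$, commutes with $x$ and $\theta$, and satisfies
\[p_f\,\Phi=\Phi\,(p_f+rf(x)).\]
\end{proposition}

\begin{proof}
We treat the moves one at a time. Call a bimodule map \emph{constant} if its matrix with respect to the states has entries in $\Q$. Constant maps commute with all our operators.

\emph{Braid relations.} Distant letters commute through a constant isomorphism. The standard homotopy equivalence from the complex of $\sigma_i^{\pm1}\sigma_i^{\mp1}$ to $R$ has two components. Up to sign, they are the identity of $R$ and the map
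\[B_i\otimes_RB_i\to R,\qquad g_0\otimes g\otimes g_1\mapsto g_0\,\frac{g-s_ig}{x_i-x_{i+1}}\,g_1 .\]
In $L_J$ the denominator is absorbed by the factor $\alpha_j^{-1}$ of the negative letter. The map becomes the sum, or the difference, of the values at two states, so it is constant.

Now consider $\sigma_i\sigma_{i+1}\sigma_i$. Write $B_s=B_i$ and $B_{s'}=B_{i+1}$, and omit the tensor signs. The sub-bimodules generated by $1$ in each term form a subcomplex. It differs from the whole complex in two terms only, where it consists of the direct summands $B_{ss's}\subset B_sB_{s'}B_s$ and $B_s\subset B_sB_s$. The quotient complex is a surjection between two equally shifted copies of $B_s$, so it is contractible.

In the subcomplex, the term $B_s\subset B_sB_s$ maps diagonally, up to sign, to $B_s\oplus B_s$. Dividing by this contractible piece leaves
\[B_{ss's}\longrightarrow B_sB_{s'}\oplus B_{s'}B_s\longrightarrow B_s\oplus B_{s'}\longrightarrow R,\]
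where every component sends $1$ to $\pm1$. This complex is symmetric in $s$ and $s'$, up to changing the signs of its terms.

Over $\K$, the summand $B_{ss's}$ consists of the functions of a state which depend only on its permutation. This subspace is defined by constant equations. Hence our operators act on the Hochschild cohomology of the intermediate complexes, and all the maps we have used are constant. The same holds inside a longer word.

\emph{Conjugation.} For a cyclic permutation of the word we use the trace isomorphism $\HH(M\otimes_RM')\cong\HH(M'\otimes_RM)$. It is natural in $M$ and $M'$, so after localising it can be computed one state at a time. On a closed state it permutes the $x_l$ and the $\theta_l$ simultaneously, up to a sign depending on the state. Our operators are invariant under such permutations.

\emph{Stabilisation.} Append $\sigma_n^{\pm1}$ to $\beta$, and put $\alpha=x_n-x_{n+1}$ and $P=C(\beta)[\alpha]$. The terms whose index set omits the new letter give $P\oplus P\,d\alpha$. The other terms come, before twisting, from the bimodules
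\[L_J[x_{n+1},y]\big/\big((y-x_n')(y-x_{n+1})\big).\]
Their Koszul differential is multiplication by
\[\sum_{l\leq n}(x_l-x_l')\theta_l+(y-x_{n+1})\,d\alpha.\]
Multiplication by $y-x_{n+1}$ is a split map, with kernel $(y-x_n')L_J[x_{n+1}]$ and cokernel $L_J[x_{n+1}]$. On closed states $y-x_n'=-\alpha$. So these terms give $\alpha P\oplus P\,d\alpha$, which has to be divided by $\alpha$ if the letter is negative.

Thus $C(\beta\sigma_n)$ is the cone of the inclusion
\[\alpha P\oplus P\,d\alpha\longrightarrow P\oplus P\,d\alpha.\]
Restricting forms to $\{\alpha=0\}$ is a quasi-isomorphism onto $C(\beta)$, and it commutes with $\delta$, $\iota_f$ and $p_f$. Likewise, $C(\beta\sigma_n^{-1})$ is the shifted cone of
\[P\oplus P\,d\alpha\longrightarrow P\oplus P\,\frac{d\alpha}{\alpha}.\]
The residue $\omega\wedge d\alpha/\alpha\mapsto\omega|_{\alpha=0}$ is a quasi-isomorphism onto $C(\beta)$. It preserves the weight, lowers $k$ and $t$ by one, and commutes with $\delta$. By \eqref{eq:dlog}, it commutes with $\iota_f$ and transforms $p_f$ into $p_f+f(x_n)$. Since $x_n$ acts on homology as $x$, the proposition follows.
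\end{proof}

\section{The action of $\mathfrak{sl}(2|1)$}\label{sec:action}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $d_1=\iota_X$ and $\wt=(q+a)/2$. So the two relations and the invariance follow from Propositions \ref{prop:cartan} and \ref{prop:markov}.

Let $h=q/2$ and $z=a/2$, regarded as operators on $\Hb(K)$. The operator $E$ raises $h$ by two and commutes with $z$. By Theorem \ref{thm:GHM}, there is a unique $F$ such that $(E,h,F)$ is an $\mathfrak{sl}_2$-triple, and $F$ commutes with $z$. Thus $\mathrm{End}(\Hb(K))$ is a finite-dimensional $\mathfrak{sl}_2$-module.

In terms of forms we have
\[E=\sum c_{jl}\,\alpha_j\alpha_l\,b_jb_l\qquad\text{and}\qquad [E,\delta]=-\sum c_{jl}\,d(\alpha_j\alpha_l)\,b_jb_l.\]
The maps $b_j$ change $J$ but not the state. So they commute with $\iota_X$, and with multiplication by $\alpha_l$ and by $d\alpha_l$. The products $b_jb_l$ commute with each other. Therefore
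\begin{equation}\label{eq:serre}
[E,d_1]=0\qquad\text{and}\qquad[E,[E,\delta]]=0.
\end{equation}
(The first identity is also in \cite{CG}.)

The operators $d_1$ and $\delta$ have $h$-weights $1$ and $-1$. In an irreducible $\mathfrak{sl}_2$-module of dimension greater than two, $E$ is injective in weight $1$, and $E^2$ is injective in weight $-1$. Set $d_1'=[F,d_1]$ and $\delta'=[E,\delta]$. By \eqref{eq:serre}, each of the pairs $(d_1,d_1')$ and $(\delta',\delta)$ spans a copy of the standard module $V$, or is zero. In particular, $[F,\delta]=0$ and $[F,\delta']=\delta$.

On each pair, the anticommutator $\{\,,\}$ is an equivariant map from the irreducible module $\mathrm{Sym}^2V$. It vanishes, because $d_1^2=\delta^2=0$. Applying $\mathrm{ad}\,E$ and $\mathrm{ad}\,F$ to the relation $\{d_1,\delta\}=h+z$, we obtain
\[\{d_1,\delta'\}=-2E,\qquad\{d_1',\delta\}=2F,\qquad\{d_1',\delta'\}=h-z.\]

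We have now computed all the brackets among our eight operators. They agree with those of the following basis of $\mathfrak{sl}(2|1)$, written with matrix units $m_{ij}$, where the index $3$ is odd:
\[E=m_{12},\quad F=m_{21},\quad h=m_{11}-m_{22},\quad z=m_{11}+m_{22}+2m_{33},\]
\[d_1=m_{13},\quad d_1'=m_{23},\quad \delta=2m_{31},\quad\delta'=-2m_{32}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:structure}]
In non-zero weight, $\delta/\wt$ is a contracting homotopy for $d_1$. Suppose that $\beta$ has at most one negative letter. By \eqref{eq:range}, its weight zero part lies in levels $0$ and $1$, so there is no room for higher differentials. The spectral sequence for $\Cb(\beta)$ converges to $\Q$, because $\Q[x]\otimes\Lambda(\theta)$ has one-dimensional $d_1$-homology. This proves (1).

The grading $t+\wt$ commutes with $\mathfrak{sl}(2|1)$, and together with $h$ and $z$ it determines $\tau$. So we may compute the Poincar\'e polynomial from a composition series of each of its eigenspaces. By the classification in \cite{SNR}, a finite-dimensional simple $\mathfrak{sl}(2|1)$-module is, up to parity, of one of two kinds:
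\begin{itemize}
\item \emph{typical}, in which case it is free over $\Lambda(\delta,\delta')$;
\item \emph{atypical}, in which case it is $\mathrm{Sym}^m(\Q^{2|1})$ or its dual, for some $m\geq0$.
\end{itemize}

The degrees of $\delta$ and $\delta'$ are $a^2q^{-2}\tau$ and $a^2q^2\tau^3$, so the typical factors account for $Q$. An atypical factor has character $\tau^bZ_{\pm m}$, which contains exactly one monomial with $q+a=0$, namely $\tau^b(a/q)^{\pm2m}$. This gives the formula and the bound on $r$.

Finally, let $\beta$ be positive. The elements of weight zero in $L_J\otimes\Lambda(\theta_1,\dots,\theta_n)$ are the constants. If $J\neq\emptyset$, then $J$ has a state which is not closed, so $1$ is not a Koszul cocycle. Hence the weight zero part of $\Hb(\beta)$ is one-dimensional. It has $\tau=0$ and $a=sl(\beta)+1=2g$.
\end{proof}

\subsection{Examples}

For the positive trefoil $\sigma_1^3$, put $\alpha=x_1-x_2$. The three generators correspond to the forms $1$, $\alpha^2$ and $\alpha\,d\alpha$. We have $\delta(\alpha^2)=2\alpha\,d\alpha$ and $d_1(\alpha\,d\alpha)=\alpha^2$, and the homology is the defining representation $\Q^{2|1}$.

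For the figure-eight knot and for $T(3,4)$, the Poincar\'e polynomials in \cite{DGR} decompose as
\[Z_0+a^{-2}\tau^{-2}(1+a^2q^{-2}\tau)(1+a^2q^2\tau^3)\quad\text{and}\quad Z_3+a^6\tau^4(1+a^2q^{-2}\tau)(1+a^2q^2\tau^3).\]

By Proposition \ref{prop:cartan}, each of Rasmussen's differentials is a commutator: $d_{N+1}=[d_1,p_{X^N}]$. Since $d_2\neq0$ on $\Hb(T(3,4))$, the operator $p_X$ is non-zero there.

\section{Bennequin-type inequalities and transverse invariants}\label{sec:transverse}

\subsection{The inequalities}

On $\theta_{l_1}\cdots\theta_{l_k}$, the operator $p_{X^m}$ acts as the $m$-th power sum of $x_{l_1},\dots,x_{l_k}$. Define operators $e_j$ by Newton's identity
\[\sum_{j\geq0}e_jY^j=\exp\Big(\sum_{m\geq1}(-1)^{m-1}p_{X^m}\frac{Y^m}{m}\Big).\]
Then $e_j$ acts as the $j$-th elementary symmetric function of the same variables. Hence
\begin{equation}\label{eq:newton}
e_j=0\ \text{ in levels }k<j,\qquad\text{and}\qquad D_{X^{N-1}}=e_k^{N-1}\ \text{ in level }k.
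\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bennequin}]
For $m\geq1$, the correction $rx^m$ in Proposition \ref{prop:markov} vanishes on $\Hb$. So the operators $p_{X^m}$ on $\Hb(K)$ are knot invariants, and so are the $e_j$. Compute them from a braid representing $T$. If $e_j\neq0$ in $a$-grading $a_0=sl(T)+1+2k$, then $k\geq j$ by \eqref{eq:newton}. This is the first inequality. Taking $j=0$ and $a_0=S(K)$ gives $sl(T)+1\leq S(K)$.

Since $sl(T)+1$ and $S(K)$ have the same parity, it remains to show that equality implies $S(K)\geq0$. If equality holds, there is a $\partial$-cycle $\omega$ of level zero with $\lambda(\omega)\neq0$. We may take $\omega$ in $\Cb(\beta)$ and of weight zero, so that its $q$-grading is $-S(K)$.

We claim that $\lambda E=0$. A non-zero value could only come from an element of weight $-2$ in $\HH^0(L_{\{j,l\}})$, where $j$ and $l$ are negative letters. The elements of weight $-2$ in $L_{\{j,l\}}$ are the multiples of $(\alpha_j\alpha_l)^{-1}$. This function does not vanish on the state $\{j\}$, which is not closed, so it is not a Koszul cocycle. The claim follows.

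Hence $[\omega]$ is not in the image of $E$. By Theorem \ref{thm:GHM}, that image contains every class of positive $q$-grading. We conclude that $S(K)\geq0$.
\end{proof}

\subsection{The Plamenevskaya and Wu invariants}

\begin{proof}[Proof of Theorem \ref{thm:psi}]
Let $\beta$ and $\beta'$ be braids representing $T$ and $T'$. Write $S=S(K)$ and $D=D_{X^{N-1}}$. By Proposition \ref{prop:cartan}, $D$ is a filtered chain map $C_N(\beta)\to C_1(\beta)$. It is the identity in level zero, so
\[\psi_N(\beta)=\psi_1(\beta)\circ D_*.\]

Since $\mathscr{F}_{S-2}H_1=0$, the form $\psi_N(\beta)$ vanishes on $\mathscr{F}_{S-2}H_N$. On $\mathscr{F}_SH_N/\mathscr{F}_{S-2}H_N$ it is the map induced by $D$ on the limit pages of the two spectral sequences, followed by the isomorphism $\psi_1$. These pages are subquotients of $H(\beta)$, and the map between them is determined by the action of $D$ on $H(\beta)$.

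The zigzag of Proposition \ref{prop:markov} induces isomorphisms of both spectral sequences, which equal $\Phi$ on their common first page. It also induces filtered isomorphisms of $H_N$ and of $H_1$. As the self-linking numbers agree, we have $r=0$. So $\Phi$ preserves the level and commutes with every $p_f$. By \eqref{eq:newton}, it commutes with $D$.

Therefore $\psi_N(\beta')\circ\Phi=\mu\,\psi_N(\beta)$ on $\mathscr{F}_SH_N$, where $\mu\neq0$ is defined by $\psi_1(\beta')\circ\Phi=\mu\,\psi_1(\beta)$. Rescaling $\Phi$ gives the first assertion.

If $sl(T)$ is not maximal, we may take $T'$ to be a negative stabilisation. Then $\psi_N(T')=0$, so $\psi_N(T)$ vanishes on $\mathscr{F}_SH_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:largeN}]
The complex $C_N$ splits according to the grading $\wt+(N-1)k$. The form $\psi_N$ is supported on the summand where this grading is zero. We show that the homology of this summand lies in $\mathscr{F}_{S}$, where $S=S(K)$.

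Suppose that $sl(T)$ is $2j$ less than the maximum, and write $S=sl(T)+1+2\kappa$. Theorem \ref{thm:bennequin} gives $\kappa\geq j$. Stabilising the given word $j$ times yields a word with self-linking number $sl(T)$ and with $\nu+j$ negative letters. By \eqref{eq:range} and Proposition \ref{prop:markov}, the first page of our summand vanishes in level $k$ unless
\[Nk\leq\nu+j.\]
This inequality fails for $k\geq\max(1,j)$, because then $(N-1)k>\nu$ and $k\geq j$.

If $\kappa\geq1$, the homology of the summand therefore lies in $\mathscr{F}_{S-2}$, and $\psi_N(T)=0$. If $\kappa=0$, it lies in $\mathscr{F}_S$. In this case there is a $\partial$-cycle of level zero on which $\lambda$ is non-zero. It is also a cycle in $C_N$, so $\psi_N(T)\neq0$.

In both cases Theorem \ref{thm:psi} determines the whole of $\psi_N$. Finally, $\kappa=0$ implies $S\geq0$ by Theorem \ref{thm:bennequin}, that is, $sl(T)\geq-1$.
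\end{proof}

\section{Final remarks and open questions}

Cartan's formula gives no information in weight zero. Any counterexample to the prediction of \cite{DGR} for $d_1$ must occur there.

\begin{question}
Is there a knot whose $\mathfrak{sl}_1$ spectral sequence has a non-zero higher differential on the line $q+a=0$?
\end{question}

The first inequality in Theorem \ref{thm:bennequin} contains the homological Morton-Franks-Williams inequality. We have not exhibited a knot for which it is strictly stronger.

\begin{question}
Can $e_1$ be non-zero in the lowest $a$-grading of $\Hb(K)$?
\end{question}

The last question isolates what is left of the effectiveness problem for the vanishing of $\psi$ over $\Q$.

\begin{question}
Is there a transverse knot $T$ such that $\psi(T)$ is non-zero, but vanishes on $\mathscr{F}_{S(K)}H_2(T)$?
\end{question}

Suppose that the answer is negative. Then, by Theorem \ref{thm:psi}, the vanishing of $\psi$ over $\Q$ depends only on the classical invariants, and $\psi\neq0$ implies that the self-linking number is maximal.

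\end{document}
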